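\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gtil}{\tilde{\mathfrak{g}}}
\newcommand{\Ntil}{\tilde{\mathcal{N}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\MF}{\operatorname{MF}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
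\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\af}{{\operatorname{af}}}

\begin{document}

\title[Ideals of the affine Hecke category]{Ideals of the affine Hecke category and braid-invariant subcategories of matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic zero. We classify all thick and all localizing two-sided ideals of the affine Hecke category. Its Balmer spectrum is the space of points of a stack of commuting pairs in the Lie algebra of $G$, and it satisfies the telescope conjecture. We also classify the subrepresentations of the affine braid group actions on matrix factorizations constructed by Arkhipov and Kanstrup.
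\end{abstract}

\maketitle

\section{Introduction}

Arkhipov and Kanstrup \cite{AK} attached a categorical representation of the affine braid group to every smooth variety with an action of a reductive group. We determine how these representations decompose, and we solve the same problem for the affine Hecke category itself.

\subsection{The affine Hecke category and its ideals.}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic zero. We identify its Lie algebra $\g$ with $\g^*$ by an invariant form. Let $\gtil\to\g$ be the Grothendieck--Springer map and $St=\gtil\times_\g\gtil$. The affine Hecke category is $D^b\Coh^G(St)$ with the convolution product.

The familiar ideals of this category come from Kazhdan--Lusztig theory. Lusztig \cite{Lu} matched the two-sided cells of the affine Weyl group with the nilpotent orbits in $\g$. Bezrukavnikov \cite[Section 11]{Bez} identified the cell filtration with the filtration by support in $\g$. To see all ideals one needs a second element of the Lie algebra. Set
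\[
\Ccal=\{(x,\xi)\in\g\times\g \mid [x,\xi]=0,\ \xi \text{ is nilpotent}\},
\]
and let $\Gm$ act by scaling $\xi$.

For a connected group $\Gamma$ acting on a variety $Z$, we write $|Z/\Gamma|$ for the topological space of the quotient stack. Its points correspond to the irreducible $\Gamma$-stable closed subsets of $Z$. A subset is \emph{specialization-closed} if it is a union of closed subsets. A localizing subcategory is \emph{smashing} if its right orthogonal is closed under coproducts.

\begin{thm}\label{Main1}
Let $\Hcal$ be the cocomplete affine Hecke category, whose compact objects form $D^b\Coh^G(St)$.
\begin{enumerate}
\item The thick two-sided ideals of $D^b\Coh^G(St)$ are in bijection with the specialization-closed subsets of $|\Ccal/(G\times\Gm)|$. This space is the Balmer spectrum of $D^b\Coh^G(St)$.
\item The localizing two-sided ideals of $\Hcal$ are in bijection with all subsets of $|\Ccal/(G\times\Gm)|$.
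\item Every smashing two-sided ideal of $\Hcal$ is generated by compact objects.
\end{enumerate}
The same holds for the $2$-periodic affine Hecke category of \cite{AK}, with $|\Ccal/G|$ in place of $|\Ccal/(G\times\Gm)|$.
\end{thm}

We also obtain the ideals of the Iwahori-equivariant derived category of the affine flag variety (corollary \ref{Constructible}). That category has finitely many cell ideals. It has infinitely many prime ideals as soon as the semisimple rank is at least two.

\subsection{Braid-invariant subcategories of matrix factorizations.}
Let $X$ be a smooth quasi-projective $G$-variety with an equivariant ample line bundle $L_X$. Let $\mu:T^*X\to\g^*$ be the moment map. Pairing $\mu$ with the Grothendieck--Springer map gives a potential $w$ on $\gtil\times T^*X$. By \cite{AK}, the extended affine braid group $B_\af$ acts on the category $\MF^G(\gtil\times T^*X,w)$ of equivariant matrix factorizations. Set
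\[
I_X=\{(x,m)\in\g\times T^*X \mid x \text{ lies in the stabilizer of } m,\ \mu(m)\text{ is nilpotent}\}.
\]

\begin{thm}\label{Main2}
The thick subcategories of $\MF^G(\gtil\times T^*X,w)$ stable under $B_\af$ and under tensoring with $L_X^{\pm1}$ are in bijection with the specialization-closed subsets of $|I_X/G|$. For affine $X$ the condition involving $L_X$ can be omitted.
\end{thm}

Both theorems are cases of a result on the convolution category of any projective equivariant map from a smooth variety to a representation. It is stated in section \ref{Setup}.

\subsection{Earlier work.}
Neeman \cite{N1} classified the localizing subcategories of the derived category of a Noetherian ring and proved the telescope conjecture for it. Stevenson \cite{St} treated singularity categories of hypersurfaces and complete intersections. Hirano \cite{H2} classified the thick tensor submodules of matrix factorizations on a scheme, and Hall and Rydh \cite{HR} studied the telescope conjecture for stacks. All of these results concern actions of the symmetric tensor product. Section \ref{Supports} is an equivariant version of them and follows Neeman's method. Our contribution is the classification for convolution, which is not commutative. For such products we use the Balmer spectrum as defined by Nakano, Vashaw and Yakimov \cite{NVY}.

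The support used below is the Koszul dual form of the singular support of Arinkin and Gaitsgory \cite{AG}. Our lemma \ref{Key} is a pointwise counterpart of their results on proper push-forward. Ben-Zvi, Nadler and Preygel \cite{BNP} used singular support to describe the center and the trace of the affine Hecke category through a commuting stack. The idea that modules over a convolution category live over a conical subset of a cotangent bundle belongs to the theory of ind-coherent sheaves of categories of Arinkin, di Fiore and Stefanich; see \cite{Dh,Yiu}. We do not use that theory. We know of no earlier classification of the ideals of the affine Hecke category.

\subsection{Plan of the paper.}
Section 2 recalls the braid kernels of Bezrukavnikov and Riche and shows that they generate the affine Hecke category.

Section 3 collects the facts about matrix factorizations that we need.

Section 4 describes the general setting and states the general theorems.

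Section 5 attaches an object $\delta_z$ to each critical point $z$. These objects generate every localizing subcategory stable under tensor products.

Section 6 computes the support of a convolution with $\delta_z$ and deduces the general theorems.

Section 7 passes to coherent sheaves by Koszul duality and proves theorems \ref{Main1} and \ref{Main2}.

\section{The braid kernels of Bezrukavnikov and Riche}

Fix a Borel subgroup $B$ with a maximal torus, and let $W$ be the Weyl group. The $G$-orbits on $G/B\times G/B$ are indexed by $W$. Let $St_v\subset St$ be the reduced preimage of the orbit indexed by $v$, and let $Z_v$ be its closure. For a weight $\lambda$, let $\Ocal(\lambda)$ be the corresponding line bundle on $\gtil$.

\begin{thm}[{\cite[Section 1.3]{BR}}]\label{BRthm}
The sheaves $\Ocal_{Z_s}$, for simple reflections $s$, and the line bundles $\Ocal(\lambda)$ on the diagonal are invertible for convolution and satisfy the relations of $B_\af$. Each $\Ocal_{Z_v}$ is a convolution product of sheaves $\Ocal_{Z_s}$.
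\end{thm}

We call the objects attached in this way to elements of $B_\af$ the \emph{braid kernels}. The next lemma is well known.

\begin{lemma}\label{BraidGen}
The braid kernels generate $D^b\Coh^G(St)$ as a thick subcategory.
\end{lemma}

\begin{proof}
By theorem \ref{BRthm}, each $\Ocal_{Z_v}\otimes(\Ocal(\lambda)\boxtimes\Ocal)$ is a braid kernel. Filter $St$ by closed unions of the strata $St_v$. By d\'evissage and localization, it suffices to show that the restrictions of these kernels to $St_v$ generate $D^b\Coh^G(St_v)$.

We have $St_v=G\times^H\mathfrak h$, where $H$ is the intersection of $B$ with a conjugate of $B$ and $\mathfrak h$ is its Lie algebra. An $H$-equivariant coherent sheaf on $\mathfrak h$ has a left resolution by sheaves $U\otimes\Ocal$, with $U$ a finite-dimensional representation of $H$. Equivariant Ext groups vanish in large degrees, so the sheaf is a direct summand of a finite truncation of this resolution. Since $H$ is connected and solvable, each $U$ is filtered by characters. The characters give exactly the restrictions of the bundles $\Ocal(\lambda)\boxtimes\Ocal$.
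\end{proof}

\section{Matrix factorizations}

Fix a connected reductive group $\Gamma$ and a character $\chi$ of $\Gamma$. By a \emph{$\Gamma$-variety} we mean a smooth quasi-projective variety with a $\Gamma$-action. It carries an equivariant ample line bundle by Sumihiro's theorem. A \emph{potential} is a regular function $w$ with $w(\gamma y)=\chi(\gamma)w(y)$.

\begin{defin}
A factorization of $w$ on $Y$ consists of equivariant quasi-coherent sheaves $E^0,E^1$ and equivariant maps $E^0\to E^1\to E^0\otimes\chi$ such that both composites are multiplication by $w$. We write $\D^\Gamma(Y,w)$ for the absolute derived category of factorizations, and $\MF^\Gamma(Y,w)$ for the thick subcategory generated by the coherent ones.
\end{defin}

Thus $\MF^\Gamma(Y,w)$ is the idempotent completion of the usual category, which does not affect the lattice of thick subcategories. When $\Gamma$ is trivial we omit it. In that case we also allow $Y$ to be any separated regular Noetherian scheme of finite dimension. A sheaf killed by $w$ is regarded as a factorization in even degree with zero differential.

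For a family of objects $\Scal$, let $\Loc(\Scal)$ be the localizing subcategory it generates. We use the following standard facts; see \cite{EP} and \cite[Section 3]{BFK}.

\begin{prop}\label{Facts}
\begin{enumerate}
\item $\D^\Gamma(Y,w)$ has coproducts and is compactly generated. Its compact objects form $\MF^\Gamma(Y,w)$. The absolute derived category of coherent factorizations embeds fully faithfully in it, and each coherent factorization is isomorphic to one whose terms are vector bundles.
\item Derived tensor products, which add potentials, pull-backs and push-forwards exist and preserve coproducts. They are computed with flat factorizations and \v Cech complexes. They satisfy adjunction, the projection formula and flat base change.
\item The forgetful functor $\Res:\D^\Gamma(Y,w)\to\D(Y,w)$ has a right adjoint $\Ind$ which preserves coproducts. It commutes with push-forward and with flat pull-back along equivariant maps, and
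\[
\Ind(\Res E\otimes N)\simeq E\otimes\Ind N,\qquad \Ind\Res E\simeq E\otimes\Ocal(\Gamma).
\]
\end{enumerate}
\end{prop}

All functors below are derived. Since $\Gamma$ is linearly reductive, $E$ is a direct summand of $\Ind\Res E$.

Short exact sequences of factorizations give exact triangles. The union of a sequence $E_1\subset E_2\subset\cdots$ is the cokernel of an injective endomorphism of $\bigoplus E_i$, so it lies in $\Loc(E_1,E_2,\dots)$.

We also need the following theorem of Neeman \cite{N2}. If $\Scal$ is a family of compact objects, then
\begin{equation}\label{Neeman}
\text{the compact objects of $\Loc(\Scal)$ form the thick subcategory generated by $\Scal$.}
\end{equation}

By a \emph{point} of $Y$ we mean a map $z:\Spec F\to Y$ for some field $F\supset k$. We also write $z$ for its class in $|Y/\Gamma|$. Two points have the same class exactly when they become $\Gamma$-conjugate over a common field extension. The category $\D(\Spec F,c)$ is zero for $c\neq0$. For $c=0$ it is the category of $\mathbb Z/2$-graded vector spaces.

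\begin{defin}
The support of $E\in\D^\Gamma(Y,w)$ is
\[
\supp E=\{z\in|Y/\Gamma| \mid z^*\Res E\neq0\}.
\]
We write $\Crit(w)$ for the reduced closed subscheme defined by $w=0$ and $dw=0$.
\end{defin}

Support commutes with pull-back. The support of any object of $\Loc(\Scal)$ lies in the union of the supports of the objects of $\Scal$.

\section{Ideals and submodules coming from projective maps}\label{Setup}

Let $V$ be a representation of $\Gamma$ and $V'=V^*\otimes\chi$. Let $Y$ be a $\Gamma$-variety with an equivariant ample line bundle $L$ and a projective equivariant map $\nu:Y\to V$. Following \cite{AK}, set
\[
\Hcal=\D^\Gamma(Y\times Y\times V',h),\qquad h(y_1,y_2,\xi)=\langle\xi,\nu(y_1)-\nu(y_2)\rangle.
\]

Let $M$ be another $\Gamma$-variety with an equivariant ample line bundle $L_M$, an equivariant map $\mu:M\to V'$ and a potential $u$. Set
\[
\Mcal=\D^\Gamma(Y\times M,w),\qquad w(y,m)=\langle\mu(m),\nu(y)\rangle+u(m).
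\]
With $p=\mathrm{id}\times\mathrm{id}\times\mu:Y\times Y\times M\to Y\times Y\times V'$, define
\[
A*E=p_{13*}(p^*A\otimes p_{23}^*E),\qquad A\in\Hcal,\ E\in\Mcal.
\]
If $M=Y\times V'$, with $\mu(y,\xi)=\xi$ and $u(y,\xi)=-\langle\xi,\nu(y)\rangle$, then $\Mcal=\Hcal$ and $*$ is the convolution product. In general $*$ is an action of $\Hcal$ on $\Mcal$. Associativity follows from base change and the projection formula as in \cite[Section 6.1]{AK}.

We write $\Hcal^c$ and $\Mcal^c$ for the subcategories of compact objects. A \emph{submodule} of $\Mcal$ is a subcategory stable under $\Hcal$ and under tensoring with $L_M^{\pm1}$. Submodules of $\Mcal^c$ are defined in the same way using $\Hcal^c$. For affine $M$ we take $L_M=\Ocal_M$.

Define
\[
\tilde\Lambda=\{(y,\xi)\in Y\times V' \mid \xi\circ d\nu_y=0\},\qquad
\Lambda=(\nu\times\mathrm{id})(\tilde\Lambda)\subset V\times V'.
\]
Differentiating $h$ gives $\Crit(h)=\tilde\Lambda\times_\Lambda\tilde\Lambda$ as sets. Let $\pi:\Crit(h)\to\Lambda$ be the projection.

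A point $(y,m)$ lies in $\Crit(w)$ exactly when $(y,\mu(m))\in\tilde\Lambda$ and $m$ is a critical point of $\langle\mu(-),\nu(y)\rangle+u$ with value zero. The second condition depends only on $q(y,m):=(\nu(y),m)$. Hence for $(y,m)\in\Crit(w)$ and $y'\in Y$ we have
\begin{equation}\label{Fibre}
(y',y,\mu(m))\in\Crit(h)\iff (y',m)\in\Crit(w)\ \text{ and }\ q(y',m)=q(y,m).
\end{equation}
Let $\Lambda_M=q(\Crit(w))$, and define $\rho:\Lambda_M\to\Lambda$ by $\rho(x,m)=(x,\mu(m))$. The maps $\pi:\Crit(h)\to\Lambda$ and $q:\Crit(w)\to\Lambda_M$ are proper and surjective.

We will see that supports always lie in the critical locus. For subsets $S\subset|\Lambda/\Gamma|$ and $T\subset|\Lambda_M/\Gamma|$, set
\[
\Hcal_S=\{A \mid \pi(\supp A)\subset S\},\qquad \Mcal_T=\{E \mid q(\supp E)\subset T\}.
\]

\begin{thm}[Main theorem]\label{Ideals}
\begin{enumerate}
\item The map $S\mapsto\Hcal_S$ is a bijection from the subsets of $|\Lambda/\Gamma|$ to the localizing two-sided ideals of $\Hcal$.
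\item The map $S\mapsto\Hcal_S\cap\Hcal^c$ is a bijection from the specialization-closed subsets to the thick two-sided ideals of $\Hcal^c$.
\item The ideal $\Hcal_S$ is smashing if and only if it is generated by compact objects, if and only if $S$ is specialization-closed.
\item The products of objects of $\Hcal_S$ with objects of $\Hcal_{S'}$ generate the ideal $\Hcal_{S\cap S'}$. The Balmer spectrum of $\Hcal^c$ is homeomorphic to $|\Lambda/\Gamma|$.
\end{enumerate}
\end{thm}

\begin{thm}\label{Modules}
Statements (1)--(3) hold for submodules of $\Mcal$ and $\Mcal^c$, with $\Lambda_M$ and $\Mcal_T$ in place of $\Lambda$ and $\Hcal_S$. The submodule generated by $\Hcal_S*\Mcal$ is $\Mcal_{\rho^{-1}(S)}$. In particular, $A\in\Hcal$ acts on $\Mcal$ by zero if and only if $\pi(\supp A)$ is disjoint from the image of $\rho$.
\end{thm}

The proof has two steps. Stability under tensor products already forces a subcategory to be generated by objects concentrated at single critical points. Convolution then moves such an object along the whole fibre of $q$, and nowhere else.

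\section{Supports of matrix factorizations}\label{Supports}

In this section $Y$ is any $\Gamma$-variety with an equivariant ample line bundle $L$ and a potential $w$. The letter $U$ always denotes a finite-dimensional representation of $\Gamma$.

For an $F$-point $z$ with $w(z)=0$, set
\[
\delta_z=\Ind z_*F\in\D^\Gamma(Y,w).
\]
Its underlying sheaf is the push-forward of the structure sheaf along the orbit map $\Gamma_F\to Y$. The same construction for the zero potential gives an object $\delta_z^0\in\D^\Gamma(Y,0)$, for every point $z$. Adjunction and the projection formula give
\begin{equation}\label{Delta}
\Hom(E,\delta_z)\simeq\Hom(z^*\Res E,F),\qquad E\otimes\delta^0_z\simeq\Ind z_*z^*\Res E.
\end{equation}
So $E\otimes\delta_z^0$ is zero if $z\notin\supp E$. If $z\in\supp E$, it is a non-empty direct sum of shifts of $\delta_z$.

\begin{lemma}\label{Realize}
\begin{enumerate}
\item The support of any object lies in $|\Crit(w)/\Gamma|$.
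\item The support of a compact object is closed.
\item If $Z\subset\Crit(w)$ is reduced, closed and $\Gamma$-stable, then $\supp\Ocal_Z=|Z/\Gamma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compact generation it suffices to treat a factorization by vector bundles, with differential $d$. Its fibre at $z$ is zero if $w(z)\neq0$. Suppose that $w(z)=0$ and that $(\partial w)(z)\neq0$ for a local vector field $\partial$. Trivialize the bundles and differentiate $d^2=w$. This gives $d\,(\partial d)+(\partial d)\,d=\partial w$, so the fibre at $z$ is contractible.

(2) For a factorization by vector bundles, acyclicity of the fibre is an open condition on $w^{-1}(0)$, by semicontinuity of rank. If $E$ is a direct summand of such a factorization, then $E\oplus E[1]$ is the cone of an endomorphism of it. Hence $E\oplus E[1]$ is again represented by vector bundles, and it has the same support as $E$.

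(3) The object $\Ocal_Z$ vanishes outside $Z$. Near a smooth closed point $z$ of $Z$, let $Z$ be cut out by local coordinates $t_1,\dots,t_c$, and write $w=\sum t_iw_i$. Since $dw$ vanishes along $Z$, so do the $w_i$. Near $z$ the object $\Ocal_Z$ is isomorphic to the Koszul factorization of $(t_i;w_i)$; see \cite[Section 3]{BFK}. The differential of this factorization vanishes at $z$, so $z\in\supp\Ocal_Z$. Such points are dense in $Z$, and the support is closed by (2).
\end{proof}

\begin{lemma}\label{Ample}
The objects $U\otimes L^n$, $n\in\mathbb Z$, generate $\D^\Gamma(Y,0)$ as a localizing subcategory.
\end{lemma}

\begin{proof}
Let $P$ be a coherent factorization of zero. The kernel of its differential is a subfactorization, and both it and the quotient have zero differential. So it suffices to treat a single equivariant coherent sheaf.

Such a sheaf has a left resolution by sheaves $U\otimes L^n$. Equivariant Ext groups vanish above degree $\dim Y$. Hence the sheaf is a direct summand, in $D^b\Coh^\Gamma(Y)$, of a finite truncation of the resolution. Now apply the exact totalization functor $D^b\Coh^\Gamma(Y)\to\MF^\Gamma(Y,0)$.
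\end{proof}

\begin{prop}\label{Points}
For every $E\in\D^\Gamma(Y,w)$,
\[
\Loc(E\otimes U\otimes L^n \mid U,\ n\in\mathbb Z)=\Loc(\delta_z \mid z\in\supp E).
\]
In particular, an object with empty support is zero.
\end{prop}

\begin{proof}
By lemma \ref{Ample}, the left side contains $E\otimes\delta_z^0$ for every $z$. By \eqref{Delta} it contains $\delta_z$ for every $z\in\supp E$.

For the other inclusion we use the Cousin resolution of $\Ocal_Y$, which is finite because $Y$ is regular. Its terms are direct sums of injective hulls of residue fields $k(y)$. Each hull is the union of its submodules killed by $\mathfrak m_y^n$, and the successive quotients are $k(y)$-vector spaces. Therefore, in $\D(Y,0)$,
\[
\Ocal_Y\in\Loc(y_*k(y) \mid y\in Y).
\]
Apply the functor $\Ind(\Res E\otimes-)$, which is exact and preserves coproducts. We get
\[
\Ind\Res E\in\Loc(E\otimes\delta_y^0 \mid y\in Y)\subset\Loc(\delta_z \mid z\in\supp E).
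\]
So the direct summand $E$ lies in the right side. The same argument applies to $E\otimes U\otimes L^n$, whose support is contained in that of $E$.
\end{proof}

\begin{rem}\label{Extension}
For trivial $\Gamma$, the last two proofs work without change for smooth quasi-projective varieties over any field containing $k$.
\end{rem}

\begin{lemma}\label{OnePoint}
If $z\in\Crit(w)$, then $\supp\delta_z=\{z\}$.
\end{lemma}

\begin{proof}
The object $\Ocal_{\Crit(w)}$ has non-zero fibre at $z$ by lemma \ref{Realize}. So $\delta_z\neq0$ by \eqref{Delta}, and its support is non-empty by proposition \ref{Points}.

Let $z'\neq z$ in $|Y/\Gamma|$. Some $\Gamma$-stable closed subset $Z\subset Y$ contains exactly one of the two points. If it contains $z$, then $\delta_z$ vanishes on $Y\setminus Z$, so $z'\notin\supp\delta_z$. If it contains $z'$, regard $\Ocal_Z$ as a factorization of zero. Then
\[
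\Ocal_Z\otimes\delta_z\simeq\Ind z_*z^*\Res\Ocal_Z=0,
\]
whereas $z'\in\supp\Ocal_Z$. Taking fibres at $z'$, we again get $z'\notin\supp\delta_z$.
\end{proof}

\begin{cor}\label{Tensor}
The localizing subcategories of $\D^\Gamma(Y,w)$ stable under tensoring with all $U\otimes L^n$ are in bijection with the subsets $\Sigma\subset|\Crit(w)/\Gamma|$. The subcategory attached to $\Sigma$ is
\[
\{E \mid \supp E\subset\Sigma\}=\Loc(\delta_z \mid z\in\Sigma).
\]
\end{cor}

\begin{proof}
The two descriptions agree by proposition \ref{Points} and lemma \ref{OnePoint}. The lemma also shows that they determine $\Sigma$. Given a stable localizing subcategory, let $\Sigma$ be the union of the supports of its objects. By proposition \ref{Points} it contains $\delta_z$ for all $z\in\Sigma$. So it is the subcategory attached to $\Sigma$.
\end{proof}

\section{Convolution}

We return to the setting of section \ref{Setup}.

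\subsection{Convolution with a point}

For an equivariant vector bundle $P$ on $Y$, let $\Delta(P)\in\Hcal^c$ be its pull-back to $Y\times V'$, pushed forward along the diagonal. By the projection formula, $\Delta(P)*E\simeq P\otimes E$. Hence every localizing submodule of $\Mcal$ is stable under tensoring with $U\otimes(L\boxtimes L_M)^n$, and corollary \ref{Tensor} applies to it.

\begin{lemma}\label{Key}
Let $z=(y,m)$ be an $F$-point of $\Crit(w)$ and let $A\in\Hcal$. Then $\supp(A*\delta_z)$ consists of the classes of the points $(y',m)$, where $y'$ is a point of $Y$ over an extension of $F$ such that $(y',y,\mu(m))\in\supp A$.
\end{lemma}

\begin{proof}
Consider the maps
\[
i:Y_F\to Y\times Y\times M,\quad y'\mapsto(y',y,m),\qquad\quad j=p_{13}\circ i:Y_F\to Y\times M.
\]
The map $i$ is the base change of $z$ along the flat map $p_{23}$. Therefore $p_{23}^*\delta_z\simeq\Ind i_*\Ocal_{Y_F}$. By the projection formula,
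\[
A*\delta_z\simeq\Ind j_*N,\qquad\text{where } N=i^*\Res p^*A\in\D(Y_F,w\circ j).
\]
The support of $N$ is the set of $y'$ with $(y',y,\mu(m))\in\supp A$. By proposition \ref{Points} and remark \ref{Extension},
\[
\Loc(N\otimes L^n \mid n\in\mathbb Z)=\Loc(\delta_{y'} \mid y'\in\supp N)
\]
in $\D(Y_F,w\circ j)$. The functor $\Ind j_*$ is exact and preserves coproducts. Applying it gives
\[
\Loc\bigl((A*\delta_z)\otimes L^n \mid n\in\mathbb Z\bigr)=\Loc\bigl(\delta_{(y',m)} \mid y'\in\supp N\bigr).
\]
Each of these points $(y',m)$ lies in $\Crit(w)$, by lemma \ref{Realize}(1) and \eqref{Fibre}. Now compare the supports of the two sides using lemma \ref{OnePoint}.
\end{proof}

\begin{proof}[Proof of part (1) of theorems \ref{Ideals} and \ref{Modules}]
We begin with $\Mcal$. By corollary \ref{Tensor}, it is enough to prove the following. The subcategory $\Loc(\delta_z\mid z\in\Sigma)$ is stable under $\Hcal$ if and only if $\Sigma$ is a union of fibres of
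\[
q:|\Crit(w)/\Gamma|\to|\Lambda_M/\Gamma|.
\]

By lemma \ref{Key} and \eqref{Fibre}, the support of $A*\delta_z$ lies in the fibre of $q$ through $z$. Since $A*-$ preserves coproducts, the condition is sufficient.

Conversely, let $z$ and $z'$ lie in one fibre. Extend the field and translate one of the points by $\Gamma$. We may then assume that $z=(y,m)$ and $z'=(y',m)$ with $\nu(y)=\nu(y')$. By \eqref{Fibre}, the point $(y',y,\mu(m))$ lies in $\Crit(h)$, which is the support of $A=\Ocal_{\Crit(h)}$. Lemma \ref{Key} gives $z'\in\supp(A*\delta_z)$. So the condition is necessary.

Now take $\Mcal=\Hcal$. Tensoring with $L_M$ is right convolution with $\Delta(L)$, so a two-sided ideal is a submodule. We have just shown that stability under left convolution means that $\Sigma$ is stable under changing $y_1$ in $(y_1,y_2,\xi)\in\tilde\Lambda\times_\Lambda\tilde\Lambda$. The involution $(y_1,y_2,\xi)\mapsto(y_2,y_1,-\xi)$ preserves $h$ and reverses convolution. So stability under right convolution means that $\Sigma$ is stable under changing $y_2$. The two conditions together say that $\Sigma$ is a union of fibres of $\pi$.
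\end{proof}

\subsection{Compact objects and smashing ideals}

\begin{lemma}\label{Compact}
We have $\Hcal^c*\Mcal^c\subset\Mcal^c$.
\end{lemma}

\begin{proof}
For compact $A$ and $E$, the object $p^*A\otimes p_{23}^*E$ is compact. Its support $Z$ is closed and lies in the locus $\nu(y_1)=\nu(y_2)$. So $Z$ is proper over $Y\times M$ via $p_{13}$.

By lemma \ref{Realize}, proposition \ref{Points} and \eqref{Neeman}, this object lies in the thick subcategory generated by twists of $\Ocal_Z$ by vector bundles. The push-forward of such a twist is a finite extension of shifts of its higher direct images. These are coherent.
\end{proof}

\begin{proof}[Proof of parts (2) and (3) of theorems \ref{Ideals} and \ref{Modules}]
We give the argument for submodules. For ideals, replace $q$ by $\pi$.

(2) Let $\Scal\subset\Mcal^c$ be a thick submodule. Since $\Hcal=\Loc(\Hcal^c)$, the category $\Loc(\Scal)$ is a localizing submodule. By part (1) it equals $\Mcal_T$, where $T$ is the union of the sets $q(\supp E)$ for $E\in\Scal$. These sets are closed because $q$ is proper. By \eqref{Neeman} we have $\Scal=\Mcal_T\cap\Mcal^c$.

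Conversely, let $T$ be specialization-closed. By lemma \ref{Compact}, $\Mcal_T\cap\Mcal^c$ is a thick submodule. It contains $\Ocal_{q^{-1}(Z)}$ for every closed $Z\subset T$. Hence it determines $T$, and it generates $\Mcal_T$.

(3) By (2), $\Mcal_T$ is generated by compact objects if and only if $T$ is specialization-closed. A localizing subcategory generated by compact objects is smashing. It remains to assume that $\Mcal_T$ is smashing and to show that $\Sigma=q^{-1}(T)$ is specialization-closed. The same then holds for $T$, since $q$ is closed and surjective.

Suppose that $z\in\Sigma$ specializes to $z'\notin\Sigma$. Let $Z\supset Z'$ be the corresponding irreducible stable closed subsets of $\Crit(w)$. Choose a discrete valuation ring $R$ with fraction field $F=k(Z)$ which dominates the local ring of $Z$ along $Z'$. We get a map $j:\Spec R\to Y\times M$ with $w\circ j=0$. Its generic point represents $z$ and its closed point represents $z'$.

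By \eqref{Delta}, $\delta_{z'}$ is right orthogonal to $\Mcal_T$. The $R$-module $F/R$ is the union of a sequence of modules of finite length, so $\Ind j_*(F/R)\in\Loc(\delta_{z'})$. Since $\Mcal_T$ is smashing, this object is also right orthogonal to $\Mcal_T$. But $\Ind j_*F=\delta_z$ lies in $\Mcal_T$. Hence the natural map
\[
\Ind j_*F\to\Ind j_*(F/R)
\]
is zero.

Let $E$ be a factorization by vector bundles isomorphic to $\Ocal_{\Crit(w)}$. Then $P=j^*\Res E^\vee$ is a $2$-periodic complex of finite free $R$-modules. Applying $\Hom(E,-[i])$, we see that
\[
H(P\otimes_RF)\to H(P\otimes_RF/R)
\]
is zero. So $H(P)\to H(P\otimes_RF)$ is surjective. An $F$-vector space which is finitely generated over $R$ is zero, so $H(P\otimes_RF)=0$. This contradicts $z\in\supp E$.
\end{proof}

\subsection{Products and prime ideals}

Recall from \cite{NVY} that a proper thick two-sided ideal $\Pcal\subset\Hcal^c$ is \emph{prime} if, for thick two-sided ideals $\Ical$ and $\Jcal$, the inclusion $\Ical*\Jcal\subset\Pcal$ implies $\Ical\subset\Pcal$ or $\Jcal\subset\Pcal$. The Balmer spectrum is the set of primes. Its closed subsets are the intersections of sets of the form $\{\Pcal\mid A\notin\Pcal\}$.

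\begin{proof}[End of the proof of theorems \ref{Ideals} and \ref{Modules}]
Let $z=(y,m)\in\Crit(w)$. If $A\in\Hcal_S$, then $A*\delta_z\in\Mcal_{\rho^{-1}(S)}$ by lemma \ref{Key}. The objects $\delta_z$ generate $\Mcal$, so $\Hcal_S*\Mcal\subset\Mcal_{\rho^{-1}(S)}$.

If $\rho(q(z))\in S$, then $A=\delta_{(y,y,\mu(m))}$ lies in $\Hcal_S$, and $z\in\supp(A*\delta_z)$ by lemma \ref{Key}. Thus $\Hcal_S*\Mcal$ generates $\Mcal_{\rho^{-1}(S)}$. The kernel of the action is a localizing two-sided ideal. By what we have just shown, it is $\Hcal_S$ for $S$ the complement of the image of $\rho$. This finishes theorem \ref{Modules}.

Next, $\Hcal_S*\Hcal_{S'}$ lies in $\Hcal_S\cap\Hcal_{S'}=\Hcal_{S\cap S'}$. Each point of $S\cap S'$ is the image of some $z=(y,y,\xi)\in\Crit(h)$, and $z\in\supp(\delta_z*\delta_z)$. So the products generate $\Hcal_{S\cap S'}$. By \eqref{Neeman}, it follows that for thick ideals $\Ical,\Jcal\subset\Hcal^c$ the thick ideal generated by $\Ical*\Jcal$ is $\Ical\cap\Jcal$.

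For $t\in|\Lambda/\Gamma|$ set
\[
\Pcal_t=\{A\in\Hcal^c \mid t\notin\pi(\supp A)\}.
\]
This is a proper thick ideal, and it is prime by the product formula. Distinct points give distinct ideals, since every closed subset has the form $\pi(\supp A)$.

Conversely, let $\Pcal=\Hcal_S\cap\Hcal^c$ be prime, with $S$ specialization-closed. Choose a minimal closed subset $Z$ not contained in $S$. It is irreducible; let $t$ be its generic point. Let $Z'$ be any closed subset not contained in $S$. Primality gives $Z\cap Z'\not\subset S$, and then minimality gives $Z\subset Z'$. So a closed subset lies in $S$ exactly when it does not contain $t$, and $\Pcal=\Pcal_t$.

Under the bijection $t\mapsto\Pcal_t$, the set $\{\Pcal\mid A\notin\Pcal\}$ corresponds to $\pi(\supp A)$. These are exactly the closed subsets, so the bijection is a homeomorphism.
\end{proof}

\section{Koszul duality}

\subsection{From factorizations to coherent sheaves}

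Let $\nu:Y\to V$ be $G$-equivariant. There are two choices of $(\Gamma,\chi)$ that we need.
\begin{itemize}
\item In the \emph{periodic} case, $\Gamma=G$ and $\chi$ is trivial. This gives the category of \cite{AK}.
\item In the \emph{graded} case, $\Gamma=G\times\Gm$ and $\chi$ is the second projection. Here $\Gm$ acts trivially on $Y$ and $V$, so it scales $V'$.
\end{itemize}
Forgetting the action of $\Gm$ is an exact monoidal functor from the graded category to the periodic one.

The derived fibre product $Y\times^R_VY$ is given by the Koszul algebra $\Ocal_{Y\times Y}\otimes\bigwedge V^*$ of the function $\nu(y_1)-\nu(y_2)$. Let $\theta_i$ be a basis of $V^*$, viewed as odd generators. Let $t_i$ be the dual basis, viewed as linear functions on $V'$. For a dg-module $N$ set
\[
\kappa(N)=\Bigl(N\otimes\Ocal(V'),\ d_N+\sum_i\theta_i\otimes t_i\Bigr).
\]

\begin{thm}\label{Koszul}
In the graded case, $\kappa$ is a monoidal equivalence $D^b\Coh^G(Y\times_V^RY)\to\Hcal^c$.
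\end{thm}

\begin{proof}
The equivalence is the theorem of Isik \cite{Is} and Shipman \cite{Sh}. When the derived fibre product is classical, as it is for $\gtil\to\g$, the equivariant form is proved in \cite{H1}. For derived zero loci see also \cite{MR} and \cite[Section 2.3]{To}.

Compatibility with convolution is the computation in \cite[Section 7.2]{AK}. It applies to all dg-modules flat over $\Ocal_{Y\times Y}$. Indeed, the convolution of two such modules $N$ and $N'$ is $p_{13*}(p_{12}^*N\otimes_{\Ocal}p_{23}^*N')$, with $\theta_i$ acting as $\theta_i\otimes1+1\otimes\theta_i$. Applying $\kappa$ to it gives the terms and the differential of $\kappa(N)*\kappa(N')$.
\end{proof}

\subsection{The affine Hecke category}

Take $Y=\gtil$ and $V=\g$. The cocomplete affine Hecke category of theorem \ref{Main1} is the graded category $\Hcal$ for these data.

\begin{proof}[Proof of theorem \ref{Main1}]
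Let $\mathfrak b$ be a Borel subalgebra containing $x$, and let $\mathfrak n=[\mathfrak b,\mathfrak b]$. The image of $d\nu$ at $(x,\mathfrak b)$ is $\mathfrak b+[\g,x]$. Its annihilator consists of the $\xi\in\mathfrak n$ with $[x,\xi]=0$. Hence $\Lambda\subset\Ccal$.

Conversely, two commuting elements lie in a common Borel subalgebra $\mathfrak b$, and the nilpotent elements of $\mathfrak b$ lie in $\mathfrak n$. So $\Lambda=\Ccal$. Now apply theorem \ref{Ideals} in the graded and periodic cases, together with theorem \ref{Koszul}.
\end{proof}

\begin{proof}[Proof of theorem \ref{Main2}]
We work in the periodic case, with $M=T^*X$, the moment map $\mu$ and $u=0$. Let $L_M$ be the pull-back of $L_X$, or the trivial bundle if $X$ is affine.

A point $m$ is critical for $\langle\mu(-),x\rangle$ exactly when the vector field of $x$ vanishes at $m$. In that case $\langle\mu(m),x\rangle=0$, and $[x,\mu(m)]=0$ by equivariance of $\mu$. Since $\Lambda=\Ccal$, we get $\Lambda_M=I_X$.

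The group $B_\af$ acts by convolution with the images of the braid kernels under $\kappa$. By lemma \ref{BraidGen} and theorem \ref{Koszul}, these images generate the graded $\Hcal^c$ as a thick subcategory. So in the periodic $\Hcal^c$, the thick subcategory they generate contains all the objects
\[
\Ocal_{\Crit(h)}\otimes U\otimes(L\boxtimes L)^n,
\]
because each of them has a graded lift. By lemma \ref{Realize}, corollary \ref{Tensor} and \eqref{Neeman}, these objects generate the periodic $\Hcal^c$.

It follows that a thick subcategory of $\Mcal^c$ is stable under $B_\af$ if and only if it is stable under $\Hcal^c$. The result is now part (2) of theorem \ref{Modules}.
\end{proof}

We end with the constructible form of the result. Take $k=\overline{\mathbb Q}_\ell$. Let $D^b_I(\mathcal Fl)$ be the Iwahori-equivariant derived category of the affine flag variety of the group dual to $G$. Set
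\[
\Ccal'=\{(x,\xi)\in\g\times\g\mid[x,\xi]=0,\ x\text{ is nilpotent}\},
\]
with $\Gm$ again scaling $\xi$.

\begin{cor}\label{Constructible}
The thick two-sided ideals of $D^b_I(\mathcal Fl)$ are in bijection with the specialization-closed subsets of $|\Ccal'/(G\times\Gm)|$. This space is its Balmer spectrum.
\end{cor}

\begin{proof}
Let $\Ntil\to\g$ be the Springer map. By \cite[Theorem 1]{Bez}, the category $D^b_I(\mathcal Fl)$ is monoidally equivalent to $D^b\Coh^G(\Ntil\times^R_\g\Ntil)$. For $Y=\Ntil$, the image of $d\nu$ at $(x,\mathfrak b)$ is $\mathfrak n+[\g,x]$. Its annihilator is the centralizer of $x$ in $\mathfrak b$. As before, this gives $\Lambda=\Ccal'$. Apply theorems \ref{Ideals} and \ref{Koszul}.
\end{proof}

\begin{rem}
The ideal of a two-sided cell corresponds to the closed subset of $\Ccal'$ where $x$ lies in the closure of one nilpotent orbit.

For $G=SL_2$ there are two cells and five primes. With $e$ a non-zero nilpotent and $s$ a non-zero semisimple element, the primes are given by the orbits of
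\[
(0,0),\quad(0,e),\quad(0,s),\quad(e,0),\quad(e,e).
\]
Now let $G$ be semisimple of rank $r$ and let $e$ be regular nilpotent. The centralizer of $e$ in $G$ is abelian, so it acts trivially on the $r$-dimensional centralizer of $e$ in $\g$. The pairs $(e,\xi)$ therefore give a family of distinct primes parametrized by $\mathbb P^{r-1}$.
\end{rem}

\begin{rem}
Characteristic zero is essential in our proof, which uses that $E$ is a summand of $\Ind\Res E$. We make no claim in positive characteristic. We also do not treat the version of the Hecke category in which $\g$ is replaced by $G$.
\end{rem}

\begin{thebibliography}{BNP}

\bibitem[AG]{AG} D. Arinkin, D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

\bibitem[AK]{AK} S. Arkhipov, T. Kanstrup, \emph{Braid group actions on matrix factorizations}, arXiv preprint, October 2015.

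\bibitem[BFK]{BFK} M. Ballard, D. Favero, L. Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES 120 (2014).

\bibitem[BNP]{BNP} D. Ben-Zvi, D. Nadler, A. Preygel, \emph{A spectral incarnation of affine character sheaves}, Compos. Math. 153 (2017).

\bibitem[Bez]{Bez} R. Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).

\bibitem[BR]{BR} R. Bezrukavnikov, S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Dh]{Dh} G. Dhillon, \emph{An informal introduction to categorical representation theory and the local geometric Langlands program}, arXiv:2205.14578.

\bibitem[EP]{EP} A. Efimov, L. Positselski, \emph{Coherent analogues of matrix factorizations and relative singularity categories}, Algebra Number Theory 9 (2015).

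\bibitem[HR]{HR} J. Hall, D. Rydh, \emph{The telescope conjecture for algebraic stacks}, J. Topol. 10 (2017).

\bibitem[H1]{H1} Y. Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau--Ginzburg models}, Compos. Math. 153 (2017).

\bibitem[H2]{H2} Y. Hirano, \emph{Relative singular locus and Balmer spectrum of matrix factorizations}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem[Is]{Is} M. U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).

\bibitem[Lu]{Lu} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).

\bibitem[MR]{MR} I. Mirkovi\'c, S. Riche, \emph{Iwahori--Matsumoto involution and linear Koszul duality}, Int. Math. Res. Not. (2015).

\bibitem[NVY]{NVY} D. Nakano, K. Vashaw, M. Yakimov, \emph{Noncommutative tensor triangular geometry}, Amer. J. Math. 144 (2022).

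\bibitem[N1]{N1} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem[N2]{N2} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. 25 (1992).

\bibitem[Sh]{Sh} I. Shipman, \emph{A geometric approach to Orlov's theorem}, Compos. Math. 148 (2012).

\bibitem[St]{St} G. Stevenson, \emph{Subcategories of singularity categories via tensor actions}, Compos. Math. 150 (2014).

\bibitem[To]{To} Y. Toda, \emph{Categorical Donaldson--Thomas theory for local surfaces}, Lecture Notes in Math. 2350, Springer, 2024.

\bibitem[Yiu]{Yiu} E. Yiu, \emph{Modeling Rozansky--Witten theory with sheaves of categories}, arXiv:2606.04502.

\end{thebibliography}

\end{document}
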